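\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{theoremKM}{Theorem KM}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\ccF}{\overline{\mathcal F}}
\newcommand{\ve}{\varepsilon}
\newcommand{\va}{\mathbf a}
\newcommand{\vv}{\mathbf v}

\begin{document}

\title{Sharp bounds for rational points near arbitrary convex curves\\ and metric Diophantine approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Beresnevich and Zorin proved that a planar curve whose curvature lies between two positive constants has $\gg\delta Q^2$ rational points of denominator at most $Q$ within distance $\delta/Q$, provided that $\delta\gg Q^{-1}$. We remove the hypothesis on the curvature and obtain the optimal constant. The lower bound holds for every convex curve, unless a positive proportion of the curve lies within $\delta/Q$ of $1/\delta$ line segments, and the order $1/\delta$ in this criterion is best possible. We also prove a sharp upper bound and a covering theorem. As an application, the Khintchine--Jarn\'{\i}k theorem holds on convex curves with a modulus of convexity of power type less than $3$, even if the curvature vanishes almost everywhere. The exponent $3$ cannot be increased.
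\end{abstract}

\section{Introduction}

The metric theory of Diophantine approximation on a planar curve rests on counting the rational points close to it. Let the curve be the graph of a function $f$ on a compact interval $I$. For $Q>1$, $\delta>0$ and an interval $J\subset I$ put
$$
N_f(Q,\delta,J):=\#\left\{(p_1/q,p_2/q)\in\Q^2:\begin{array}{l}p_1/q\in J,\ \ 0<q\le Q,\\ |f(p_1/q)-p_2/q|\le\delta/Q\end{array}\right\},
$$
where $q,p_1,p_2$ are coprime integers. A volume computation predicts the value
$$
c_*\,\delta Q^2|J|,\qquad\text{where}\quad c_*:=\frac{2}{3\zeta(3)}=0.554\ldots
$$

We first recall what is known. Let $\cF(I;c_1,c_2)$ consist of the $C^2$ functions with $0<c_1\le|f''|\le c_2$ on $I$, and let $\ccF(I;c_1,c_2)$ be its uniform closure. For $f\in\cF(I;c_1,c_2)$, Huxley \cite{Hux} proved that $N_f(Q,\delta,I)\ll\delta^{1-\ve}Q^2+Q$, and Vaughan and Velani \cite{VV} gave bounds with main term $\delta Q^2$. Beresnevich, Dickinson and Velani \cite{BDV} found the matching lower bound for $C^3$ curves. Beresnevich and Zorin \cite[Theorem~1]{BZ} then showed that
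\begin{equation}\label{BZ}
N_f(Q,\delta,J)\ge c\,\delta Q^2|J|\qquad\text{for all }f\in\ccF(I;c_1,c_2),
\end{equation}
provided that $\delta\le1$, $|J|\le\frac12$, $\delta Q\gg1$, $\delta Q^2|J|\gg1$, and either $Q\gg|J|^{-3}$ or $\delta^{-2}\gg Q\gg|J|^{-2}$. Their constants are explicit functions of $c_1$ and $c_2$. For instance, $c=2^{-87}3^{-72}$ when $c_1=c_2=1$.

Later Huang \cite{Hua} and Gafni \cite{Gaf} obtained asymptotic formulae for a closely related count. Chow \cite{Chow} deduced the predicted asymptotics of $N_f$ when $f\in\cF(I;c_1,c_2)$, $f''$ is Lipschitz and $\delta>Q^{-1+\ve}$. For the whole class $\ccF(I;c_1,c_2)$, Huang's formula requires $\delta Q^{2/3}\to\infty$. Chen \cite{Chen} allowed smooth curves with flat points of finite type. See \cite{BD} for a recent account of lower bounds.

All these results need the curvature to be bounded away from zero on some interval. They say nothing, for example, about a strictly convex $C^1$ curve with $f''=0$ almost everywhere. In this paper we consider all convex curves. Convexity alone does not give \eqref{BZ}, as the constant function $1/(2Q)$ shows, and our goal is to find the geometric condition that does.

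For $M\ge\max\{1,|I|\}$, let $\cK(I;M)$ be the class of continuous convex or concave functions on $I$ whose one-sided derivatives vary by at most $M$. Corners and straight pieces are allowed. Call an interval \emph{$h$-flat} if on this interval $f$ differs from some affine function by at most $h$. Given $f$, $J$ and $h$, define for $t\ge1$
$$
\Phi(t):=\sup\big\{|J_1\cup\dots\cup J_n|:\ n\le t\text{ and }J_1,\dots,J_n\subset J\text{ are $h$-flat intervals}\big\}.
$$
Thus $\Lambda=\Lambda(h):=\Phi(1)$ is the length of the longest $h$-flat interval in $J$. In the theorems of this section $h=\delta/Q$.

\begin{theorem}\label{t1}
There is a constant $C=C(M)$ such that for any $f\in\cK(I;M)$, any $Q>1$, any $\delta\in[Q^{-1},1]$ and any interval $J\subset I$ with $|J|\ge Q^{-1}$,
$$
-CQ^2\int_{1/\delta}^\infty\Phi(t)\,\frac{dt}{t^2}\ \le\ N_f(Q,\delta,J)-c_*\,\delta Q^2|J|\ \le\ CQ^2\int_1^\infty\Phi(t)\,\frac{dt}{t^2}.
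$$
\end{theorem}

Since $\Phi(tt')\le\min\{|J|,3t\Phi(t')\}$ for $t,t'\ge1$, we obtain the following.

\begin{corollary}
Under the same conditions let $\varphi:=\Phi(1/\delta)/|J|$, so that $\varphi\le\Lambda/(\delta|J|)$. Then
\begin{align}
N_f(Q,\delta,J)&\ge c_*\,\delta Q^2|J|\,\big(1-O_M(\varphi\log(2/\varphi))\big),\label{low}\\
N_f(Q,\delta,J)&=c_*\,\delta Q^2|J|+O_M\big(Q^2\Lambda\log(2|J|/\Lambda)\big).\label{asy}
\end{align}
\end{corollary}

So \eqref{BZ} holds with $c=c_*-\ve$ for any convex curve, as long as $1/\delta$ flat intervals cover only a small proportion of $J$. The covering theorem \cite[Theorem~2]{BZ} also extends to convex curves.

\begin{theorem}\label{t2}
There are an absolute constant $C_1$ and a constant $\ve_0=\ve_0(M,|J|)>0$ with the following property. Let $f\in\cK(I;M)$, $Q>1$, $0<\delta\le1$ and $\Lambda\le\ve_0\delta$. Then the intervals $|x-p_1/q|\le C_1(\delta Q^2)^{-1}$, taken over the points counted by $N_f(Q,\delta,J)$, cover at least half of $J$.
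\end{theorem}

We say that $f\in\cK(I;M)$ has \emph{type} $\kappa\ge2$ if its $h$-flat intervals have length $O(h^{1/\kappa})$ for all $h>0$. Functions in $\ccF(I;c_1,c_2)$ have type $2$. For each $\kappa>2$ there is a function of type $\kappa$ with $f''=0$ almost everywhere (Example~\ref{ex}). For type $\kappa$ and fixed $J$, the bound \eqref{low} and Theorem~\ref{t2} apply when $\delta\gg Q^{-1/(\kappa-1)}$. These conditions are optimal.

\begin{theorem}\label{t3}
{\rm(A)} There is an absolute constant $C$ such that, whenever $Q^{-1}\le\delta\le C^{-1}$, some $f\in\cK([0,1];C)$ has $\Lambda\le C\delta$ and $N_f(Q,\delta,[0,1])=0$.

{\rm(B)} For every $\kappa>2$ there is a function $f$ of type $\kappa$ such that, for each $\tau>1/(\kappa-1)$, we have $N_f(Q,Q^{-\tau},I)=0$ for arbitrarily large $Q$.
\end{theorem}

By (A), the number $1/\delta$ in the definition of $\varphi$ cannot be replaced by $o(1/\delta)$. The error term in \eqref{asy} is also attained, logarithm included (Remark~\ref{rlog}). For the original class of curves we can also reach the shortest possible intervals.

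\begin{theorem}\label{t4}
There is $C=C(c_1,c_2)$ such that for any $f\in\ccF(I;c_1,c_2)$, $Q>1$, $0<\delta\le1$ and $J\subset I$ with $|J|\le1$,
$$
N_f(Q,\delta,J)\ge c_*\,\delta Q^2|J|\,\Big(1-C(\delta Q)^{-1/4}-C(Q|J|^2)^{-1/2}\Big).
$$
\end{theorem}

Both conditions $\delta Q\gg1$ and $Q|J|^2\gg1$ are necessary. For the first, consider the circle $x^2+y^2=3$. For the second, note that $N_f=0$ if $f(x)=x^2$, $J=[\frac12Q^{-1/2},\frac34Q^{-1/2}]$ and $\delta\le\frac18$. The constants in our error terms are effective but, unlike those of \cite{BZ}, they are not computed.

\medskip

We turn to metric Diophantine approximation. Let $\|\cdot\|$ be the distance to the nearest integer and $\cH^s$ the Hausdorff $s$-measure. For $\psi:\N\to(0,\infty)$ put
$$
\cS_f(\psi):=\{x\in I:\max\{\|qx\|,\|qf(x)\|\}<\psi(q)\text{ for infinitely many }q\in\N\}.
$$
The graph of $f$ is \emph{extremal} if $|\cS_f(q^{-\tau})|=0$ for all $\tau>\frac12$.

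\begin{theorem}\label{t5}
{\rm(A)} Let $f$ have type $\kappa<3$, let $2-3/\kappa<s\le1$ and let $\psi$ be non-increasing. Then $\cH^s(\cS_f(\psi))$ equals $0$ or $\cH^s(I)$ according as $\sum_q q^{1-s}\psi(q)^{1+s}$ converges or diverges.

{\rm(B)} The graphs of all functions of type $\kappa$ are extremal if and only if $\kappa\le3$.
\end{theorem}

As in Elkies \cite{Elk}, we cut the neighbourhood of the curve into boxes and count lattice points in each. As in Beresnevich and Yang \cite{BY}, the error is controlled by the dual lattice. The new ingredient is a sharp non-divergence estimate for convex curves (Theorem~\ref{t6}). The usual tool, the theorem of Kleinbock and Margulis \cite{KM}, requires $(C,\alpha)$-good functions and so does not apply in this generality.

\medskip

\noindent\textbf{General problem.} Find the analogue of Theorem~\ref{t1} for arbitrary convex hypersurfaces.

\section{Functions in $\cK(I;M)$: their arcs}\label{s2}

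Replacing $f$ by $-f$ if necessary, we assume that $f$ is convex. Unless stated otherwise, implied constants depend at most on $M$.

Fix $J$ and consider the pairs $(x,\xi)$ such that $x\in\bar J$ and $\xi$ lies between the one-sided derivatives of $f|_{\bar J}$ at $x$. (At an endpoint, $\xi$ is the one that exists.) These pairs form a path along which $x$ and $\xi$ are non-decreasing. Prolong its right end vertically until $\xi$ has increased by exactly $M$ in total, and call the result $\Sigma$. Then prolong $\Sigma$ horizontally until $x$ has also increased by $M$, and call the result $\hat\Sigma$. Redefine $f$ to the right of $\bar J$ so that $df=\xi\,dx$ along $\hat\Sigma$.

An \emph{arc} $A$ is a compact connected piece of $\hat\Sigma$. Its \emph{length} $\ell_A$ and \emph{turn} $\theta_A$ are the increments of $x$ and $\xi$ along $A$, and we put $\mu_A:=(\ell_A\theta_A^2)^{1/3}$. The values of $x$ on $A$ are said to lie \emph{under} $A$. By convexity,
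\begin{equation}\label{tan}
0\le f(x')-f(x)-\xi(x'-x)\le\ell_A\theta_A\qquad\text{for }(x,\xi),(x',\xi')\in A.
\end{equation}

Let $\nu_A$ denote either $\sqrt{\ell_A\theta_A}$ or $\mu_A$. By H\"older's inequality, $\nu$ is superadditive. To \emph{cut} $A$ at a level $0<\nu_0\le\nu_A$, remove arcs with $\nu=\nu_0$ from its left end for as long as possible. If more than a point remains, prolong the remainder to the left until $\nu=\nu_0$. This covers $A$ by at most $\lceil\nu_A/\nu_0\rceil$ arcs, because if there is a remainder then the union of the removed arcs has $\nu<\nu_A$. Only the last arc can overlap the others.

By \eqref{tan}, the interval under an arc with $\ell_A\theta_A\le h$ is $h$-flat. Hence, if $L$ is the length of the longest $h$-flat interval under $A$, cutting gives
\begin{equation}\label{cut}
\ell_A\le L\big(1+\sqrt{\ell_A\theta_A/h}\big).
\end{equation}
Conversely, by convexity, the arc $A$ over the middle third of an $h$-flat interval satisfies
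\begin{equation}\label{third}
\ell_A\theta_A\le4h.
\end{equation}
These two inequalities show that
\begin{equation}\label{scale}
\Lambda(h')\le9\Lambda(h)\sqrt{h'/h}\qquad\text{for }h'\ge h.
\end{equation}

\begin{example}\label{ex}
Let $\kappa>2$. Let $f'$ be the distribution function of a random point of $[0,1]$ whose binary digits are independent and equal $0$ with probability $2^{1-\kappa}$. Then $f\in C^1$ and $f''=0$ almost everywhere, so $f$ lies in no class $\ccF$ on any subinterval. On an interval of length $\ell$ the function $f'$ increases by $\gg_\kappa\ell^{\kappa-1}$. Hence $f$ has type $\kappa$, by \eqref{third}.
\end{example}

To vectors $\va=(a_0,a_1,a_2)$ and $\vv=(q,p_1,p_2)$, which represent a line and a point, we attach the following functions on $\hat\Sigma$:
$$
F=a_0+a_1x+a_2f(x),\quad G=a_1+a_2\xi,\qquad U=p_1-qx,\quad W=p_2-qf(x)-\xi U.
$$
They satisfy
\begin{equation}\label{diff}
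dF=G\,dx,\quad dG=a_2\,d\xi,\qquad dW=-U\,d\xi,\quad dU=-q\,dx.
\end{equation}
For an arc with $\ell_A\theta_A>0$ define the norms
$$
|\va|_A:=\max_A\max\Big\{\frac{|F|}{\ell_A\theta_A},\frac{|G|}{\theta_A},|a_2|\Big\},\qquad
|\vv|^*_A:=\max_A\max\Big\{\frac{|W|}{\ell_A\theta_A},\frac{|U|}{\ell_A},|q|\Big\}.
$$
Let $\omega(A)$ and $\omega^*(A)$ be their minima on $\Z^3\setminus\{0\}$. By \eqref{diff}, each inner maximum varies along $A$ by a factor of at most $3$. Therefore
\begin{equation}\label{mono}
|\va|_A\le3|\va|_{A'}\quad\text{and}\quad|\vv|^*_A\le3|\vv|^*_{A'}\qquad\text{if }A'\subset A.
\end{equation}
For $\va\in\Z^3\setminus\{0\}$, the first non-zero number among $a_2,G,F$ is an integer, and likewise for $q,U,W$. Hence
\begin{equation}\label{omin}
\omega(A),\ \omega^*(A)\ge M^{-2}.
\end{equation}
At each point of $\hat\Sigma$ the map $\va\mapsto(F,G,a_2)$ has determinant $1$, and $\va\cdot\vv=Fq+GU+a_2W$. So cross products may be computed in the coordinates $(F,G,a_2)$ and $(q,U,W)$. This gives
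\begin{gather}
|\va\times\va'|^*_A\le2\theta_A|\va|_A|\va'|_A,\qquad|\vv\times\vv'|_A\le2\ell_A|\vv|^*_A|\vv'|^*_A,\label{cross}\\
|\det(\va,\va',\va'')|\le6\mu_A^3|\va|_A|\va'|_A|\va''|_A.\label{det}
\end{gather}

Call a family of arcs \emph{uniform} if they do not overlap, their lengths agree within a factor of $2$, and so do their turns. The next lemma replaces the $(C,\alpha)$-good property.

\begin{lemma}\label{growth}
If $A_1,\dots,A_m\subset A$ is a uniform family, then for all $\va$ and $\vv$
$$
\max_j|\va|_{A_j}\gg m^2|\va|_A\qquad\text{and}\qquad\max_j|\vv|^*_{A_j}\gg m^2|\vv|^*_A.
$$
\end{lemma}

\begin{proof}
By \eqref{mono} we may assume that $m\ge8$. Let $T=\max_j|\va|_{A_j}$, and let $\ell$ and $\theta$ be the least length and the least turn in the family. Then $|F|\le4T\ell\theta$ on every $A_j$.

Since $G$ is monotonic, it does not change sign on some arc containing $2k$ consecutive members of the family, where $k\ge m/8$. Run through them in the direction in which $|G|$ is non-decreasing, and let $z$ be the final point of the $k$th one. By \eqref{diff}, $|G(z)|\ge k\theta|a_2|$. From $z$ to the end of the $2k$th member, $F$ is monotonic and changes by at least $k\ell|G(z)|$. Thus $k\ell|G(z)|\le8T\ell\theta$, and so
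$$
|F(z)|\ll T\ell\theta,\qquad|G(z)|\ll T\theta/m,\qquad|a_2|\ll T/m^2.
$$
As $\ell_A\ge m\ell$ and $\theta_A\ge m\theta$, we get $|\va|_A\ll T/m^2$. The second inequality is proved in the same way, with $(W,U,q)$ in place of $(F,G,a_2)$ and with the roles of $x$ and $\xi$ exchanged.
\end{proof}

\section{Reduction to a non-divergence estimate}

Let $0<h\le|J|$. Cutting $\Sigma$ produces arcs $B$ with $\ell_B\theta_B=h$, which we call the \emph{$h$-caps}. Their number $n$ is at most $2\sqrt{M|J|/h}$. Put
$$
V(H):=\sum_{B:\ \omega(B)\le H}\ell_B.
$$
Then for every $t_0>0$
\begin{equation}\label{layer}
\sum_B\ell_B\min\Big\{\frac1{t_0},\frac1{\omega(B)}\Big\}=\int_{t_0}^\infty V(t)\,\frac{dt}{t^2}.
\end{equation}
We show that the counting problem reduces to estimating $V$.

\begin{lemma}\label{count}
The number of primitive integer vectors in a convex subset $\Omega$ of the ball $\{|\vv|_A^*\le R\}$ is
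$$
\operatorname{vol}(\Omega)/\zeta(3)+O\big(1+R^2\ell_A/\omega(A)\big),
$$
with an absolute implied constant.
\end{lemma}

\begin{proof}
Let $\lambda_1\le\lambda_2\le\lambda_3$ be the successive minima of $|\cdot|_A^*$. By reduction theory (see \cite{Cas}), $\Z^3$ has a basis in which the coordinates of all points of the ball satisfy $|t_i|\le R_i:=CR/\lambda_i$, with $C$ absolute. For $d\in\N$, let $E(d)$ count the integer points of $d^{-1}\Omega$ with $(t_2,t_3)\ne0$. We claim that
$$
E(d)=d^{-3}\operatorname{vol}(\Omega)+O(d^{-2}R_1R_2).
$$
If $d>R_2$, then $E(d)=0$ and $\operatorname{vol}(\Omega)\le8R_1R_2d$. If $d\le R_2$, replace summation by integration in one coordinate at a time. Lines meet $\Omega$ in intervals, so each step costs $O(d^{-2}R_1R_2)$, and so does discarding the $t_1$-axis. This proves the claim.

The axis contains only two primitive vectors. M\"obius inversion therefore gives the required formula with error $O(1+R_1R_2)$. Finally, $\omega(A)\le2\ell_A\lambda_1\lambda_2$ by \eqref{cross}.
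\end{proof}

\begin{lemma}\label{red}
If $\delta\le1$ and $h=\delta/Q\le|J|$, then for some $C=C(M)$
$$
-C\Big(n+Q^2\int_{1/\delta}^\infty V(t)\frac{dt}{t^2}\Big)\le N_f(Q,\delta,J)-c_*\delta Q^2|J|\le C\Big(n+Q^2\int_1^\infty V(t)\frac{dt}{t^2}\Big).
$$
\end{lemma}

\begin{proof}
Partition $J$ into intervals $J_B$ lying under the caps $B$. Take a point $(x_0,\xi_0)\in B$ and put $T(x)=f(x_0)+\xi_0(x-x_0)$. By \eqref{tan}, $0\le f-T\le h$ on $J_B$. The vectors $q(1,x,y)$ with $0<q\le Q$, $x\in J_B$ and, respectively,
$$
f(x)-h\le y\le T(x)+2h\qquad\text{or}\qquad f(x)+h<y\le T(x)+2h
$$
form two nested convex sets. At $(x_0,\xi_0)$ they have $U=q(x-x_0)$ and $W=q(y-T(x))$, so both sets lie in $\{|\vv|^*_B\le6Q\}$. Their difference has volume $\frac23\delta Q^2|J_B|$, and its primitive vectors are those counted by $N_f(Q,\delta,J_B)$. By Lemma~\ref{count},
$$
N_f(Q,\delta,J_B)-c_*\delta Q^2|J_B|=O\big(1+Q^2\ell_B/\omega(B)\big).
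$$
The left-hand side is also at least $-\delta Q^2\ell_B$. Now sum over $B$. For the lower bound use \eqref{layer} with $t_0=1/\delta$. For the upper bound use \eqref{omin}, and \eqref{layer} with $t_0=1$.
\end{proof}

\section{A version of Theorem BKM for convex curves}

\subsection{Statement of the result}

The following estimate plays the part that the theorem of Bernik, Kleinbock and Margulis \cite[Theorem~1.4]{BKM} plays in \cite{BDV,BZ}.

\begin{theorem}\label{t6}
For any $f\in\cK(I;M)$, any $0<h\le|J|$ and any $H\ge1$ we have $V(H)\ll\Phi(H)$.
\end{theorem}

We shall cover $\hat\Sigma$ by $O(H)$ arcs $A$ with $\mu_A\le1/(6H)$. To measure how degenerate the lattice is on $A$, put
$$
\alpha(A):=\frac1{\mu_A\,\omega(A)},\qquad\beta(A):=\frac{\theta_A}{\mu_A^2\,\omega^*(A)},\qquad u(A):=\alpha(A)^{2/3}+\beta(A)^{4/9}.
$$
We first show that $u(A)$ is bounded on average. We then bound the contribution of $A$ to $V(H)$ in terms of $u(A)$.

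\subsection{A contraction inequality}

The argument here adapts the systems of inequalities of Eskin, Margulis and Mozes \cite{EMM}. Cutting takes the place of the group action.

\begin{lemma}\label{tree}
For every $H\ge1$, the path $\hat\Sigma$ can be covered by $O(H)$ arcs $A$ with $0<\mu_A\le1/(6H)$ and $\sum_Au(A)\ll H$.
\end{lemma}

\begin{proof}
Let $K$ be a large integer. Cut an arc $A$ into at most $K$ arcs $A_j$ with $\mu_{A_j}=\mu_A/K$. The ratios $\ell_{A_j}/\ell_A$ and $\theta_{A_j}/\theta_A$ lie in $[K^{-3},1]$, so the $A_j$ fall into $O(\log^2K)$ uniform families. Let $\va$, $\va_j$, $\vv$, $\vv_j$ be integer vectors attaining $\omega(A)$, $\omega(A_j)$, $\omega^*(A)$, $\omega^*(A_j)$ respectively. They are primitive.

If $\va_j\ne\pm\va$, then \eqref{cross} and \eqref{mono} give $\omega^*(A)\le|\va\times\va_j|_A^*\le18\theta_A\,\omega(A_j)^2$. Hence $\alpha(A_j)^2\le18K^2\beta(A)$. Similarly, if $\vv_j\ne\pm\vv$, then $\omega(A)\le18\ell_A\,\omega^*(A_j)^2$, and hence $\beta(A_j)^2\le18K^4\alpha(A)$.

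Now fix one uniform family. By Lemma~\ref{growth}, among its members with $\va_j=\pm\va$ the $m$th largest value of $\alpha(A_j)$ is $O(Km^{-2}\alpha(A))$. If the family has at least $m$ members, then all their turns are at most $2\theta_A/m$. So among the members with $\vv_j=\pm\vv$ the $m$th largest value of $\beta(A_j)$ is $O(K^2m^{-3}\beta(A))$. Since $\sum m^{-4/3}$ converges, we obtain
$$
\sum_ju(A_j)\le CK^{8/9}(\log K)^2\,u(A)+C_K\big(\beta(A)^{1/3}+\alpha(A)^{2/9}\big),
$$
with $C$ absolute. Fix $K$ so that the first term is at most $Ku(A)/4$. The second term is $O_K(u(A)^{3/4}+u(A)^{1/3})$. Thus, for an absolute constant $C'$,
$$
\sum_ju(A_j)\le K\big(\tfrac12u(A)+C'\big).
$$

Start with $\hat\Sigma$ and cut $k$ times. We get at most $K^k$ arcs with $\mu_A=MK^{-k}$, and by induction $\sum u(A)\le K^k(u(\hat\Sigma)+2C')$. Here $u(\hat\Sigma)\ll1$ by \eqref{omin}. It remains to take the least $k$ with $K^k\ge6MH$.
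\end{proof}

\subsection{Properties of pencils of lines}

On each arc of Lemma~\ref{tree}, the relevant rational lines pass through one point of the projective plane. This is dual to the collinearity of rational points on short arcs that is used in \cite{Hux}.

\begin{lemma}\label{pencil}
Let $A^\circ\subset A$ be arcs with $0<\mu_A\le1/(6H)$, and let $L$ be the length of the longest $h$-flat interval under $A^\circ$. Then any collection of non-overlapping $h$-caps $B\subset A^\circ$ with $\omega(B)\le H$ and $\ell\le\ell_B<2\ell$ has
$$
O\big(1+u(A)+(L/\ell)^{1/2}\big)
$$
members.
\end{lemma}

\begin{proof}
The collection is a uniform family. We may assume that it is non-empty, so that $L\ge\ell$. Put $b=1+\beta(A)$. Then
\begin{equation}\label{b}
H^2\theta_A\le b\,\omega^*(A).
\end{equation}

\emph{Step 1: runs.} Label each cap $B$ by a primitive vector $\va$, taken up to sign, with $|\va|_B\le H$. By \eqref{mono} and \eqref{det}, any three labels have determinant less than $1$ in absolute value. So all labels lie in a plane.

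By Lemma~\ref{growth}, a label $\va$ occurs $O((H/|\va|_A)^{1/2})$ times. Let $\va_0$ attain $\omega(A)$, and discard the $O(\alpha(A)^{1/2})$ caps labelled $\va_0$. Every other label satisfies $\omega^*(A)\le|\va_0\times\va|^*_A\le2\theta_A|\va|_A^2$. By \eqref{b}, it occurs $O(b^{1/4})$ times.

List the remaining caps in their order along $A$, and split the list into maximal runs with the same label. Each run has $O(b^{1/4})$ members, so we may assume that there are at least two runs. Let $\vv$ be a primitive normal vector to the plane of the labels, and put $\sigma=|\vv|^*_A\ge\omega^*(A)$.

For each run but the last, let $D$ be the smallest arc containing this run and the first cap of the next one. The arcs $D$ of alternate runs do not overlap. Suppose that the run has $r$ members and label $\va$, and that the next label is $\va'$. Then $|\va|_D,|\va'|_D\le3H$ by \eqref{mono}, and $|\va|_D\ll H/r^2$ by Lemma~\ref{growth}. Since $\va\times\va'$ is a non-zero integer multiple of $\vv$, inequalities \eqref{cross} and \eqref{b} give
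\begin{equation}\label{vD}
\sigma/3\le|\vv|_D^*\ll\frac{\theta_DH^2}{r^2}\le\frac{\sigma b}{r^2}\cdot\frac{\theta_D}{\theta_A}.
\end{equation}
In particular, $\theta_A/b\ll\theta_D\le\theta_A$.

\emph{Step 2: the lengths of the arcs $D$.} Let $U$ and $W$ be the functions attached to $\vv$. Since $U$ is affine in $x$, it takes both signs on at most two of the arcs $D$. We claim that all the others satisfy
\begin{equation}\label{lD}
\ell\le\ell_D\ll bL^2/\ell.
\end{equation}
Put $\vartheta=bh/\ell$. At each endpoint of $D$, one of $\va,\va'$ has $|F|\le Hh$ and $|G|\le Hh/\ell$. The other has $|F|\le3H\ell_D\theta_D$ and $|G|\le3H\theta_D$. Therefore, at both endpoints,
$$
|W|\le|F_{\va}G_{\va'}-G_{\va}F_{\va'}|\le6H^2\theta_D\ell_Dh/\ell\le6\sigma\vartheta\ell_D.
$$
By \eqref{diff}, $W$ is monotonic on $D$. So this bound holds throughout $D$, and $\int_D|U|\,d\xi\le12\sigma\vartheta\ell_D$. Also $|q|\ell_D\le\max_D|U|$. The inequality $|\vv|^*_D\ge\sigma/3$ now leaves two possibilities.
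\begin{itemize}
\item $\max_D|W|\ge\sigma\ell_D\theta_D/3$. Then $\theta_D\le18\vartheta$.
\item $\max_D|U|\ge\sigma\ell_D/3$. Then $|U|\ge\sigma\ell_D/6$ on a subarc of length $\ell_D/2$, and this subarc has turn at most $72\vartheta$.
\end{itemize}
In both cases $D$ has a subarc of length $\ell_D/2$ and turn at most $72\vartheta$. By \eqref{cut}, $\ell_D/2\le L(1+6\sqrt{b\ell_D/\ell})$. This proves \eqref{lD}.

\emph{Step 3: counting.} By \eqref{lD} and the bounds on $\theta_D$, these arcs $D$ fall into $O(\log^2(2bL/\ell))$ uniform families. Suppose that one family contains $m$ arcs with $R\le r<2R$. Their turns are at most $2\theta_A/m$, so Lemma~\ref{growth} and \eqref{vD} give
$$
m^2\sigma\ll\frac{\sigma b}{R^2m}.
$$
The corresponding runs therefore contain $O(mR)=O((bR)^{1/3})$ caps. Sum over the powers of two $R\ll b^{1/4}$ and over the families. Adding the discarded caps and the (at most three) omitted runs, we find that the number of caps is
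$$
\ll\alpha(A)^{1/2}+b^{5/12}\log^2(2bL/\ell).
$$
The last term is $O(b^{4/9})$ if $L/\ell\le b$, and $O((L/\ell)^{1/2})$ otherwise.
\end{proof}

\subsection{Proof of Theorem~\ref{t6}}

We may assume that $H$ is an integer. The last cap has length at most $\Phi(1)$, and we ignore it. The other caps do not overlap.

Take the covering of Lemma~\ref{tree}. Choose non-overlapping, possibly empty, arcs $A^\circ\subset A\cap\Sigma$ that cover $\Sigma$. All but $O(H)$ caps are contained in one of them. If $L_A$ is the length of the longest $h$-flat interval under $A^\circ$, then $\sum_AL_A\ll\Phi(H)$. By Lemmas~\ref{tree} and~\ref{pencil} and the Cauchy--Schwarz inequality, the number of caps with $\omega(B)\le H$ and $\ell\le\ell_B<2\ell$ is
$$
\ll H+\sum_A(L_A/\ell)^{1/2}\ll H+\big(H\Phi(H)/\ell\big)^{1/2}.
$$
Put $\ell_0=\Phi(H)/H$. Multiply by $2\ell$ and sum over $\ell=2^{-j}\ell_0$, $j\ge0$. We see that the caps of length at most $\ell_0$ contribute $O(\Phi(H))$ to $V(H)$. By the definition of $\Phi$, fewer than $H$ caps are longer than $\ell_0$, and their total length is at most $\Phi(H)$.\qed

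\section{Proofs of Theorems~\ref{t1}, \ref{t2} and \ref{t4}}

\subsection{Proof of Theorem~\ref{t1}}

Insert Theorem~\ref{t6} into Lemma~\ref{red}. It remains to absorb the term $n$. We have $\Phi(t)=|J|$ for $t\ge n$, and $n^2\ll|J|Q/\delta\le Q^2|J|$. Hence
$$
n\ll\frac{Q^2|J|}n=Q^2\int_n^\infty\Phi(t)\,\frac{dt}{t^2}.
$$
This proves the upper bound, and also the lower bound when $n\ge1/\delta$. If $n<1/\delta$, then the left-hand side in the theorem equals $-C\delta Q^2|J|$, and the lower bound is trivial.\qed

\subsection{Proof of Theorem~\ref{t2}}

As in \cite{BDV,BZ}, we apply Minkowski's theorem and show that small denominators are rare. In this proof implied constants may also depend on $|J|$. Put $\lambda=\delta Q$ and $\ve=\Lambda/\delta$, and assume that $\ve$ is small. By \eqref{cut} we have $\Lambda\gg\sqrt h$, so $\lambda\gg\ve^{-2}$ is large.

Discard those $x\in J$ that lie under some arc $A\subset\Sigma$ with $\theta_A>\lambda^2\ell_A$. By Vitali's covering lemma they form a set of measure $O(\lambda^{-2})$. For each remaining $x$, Minkowski's linear forms theorem gives a primitive $\vv$ such that, at $(x,f'(x))$,
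\begin{equation}\label{mink}
0\le q\le Q,\qquad|U|<\lambda^{-1},\qquad|W|<\delta.
\end{equation}
Clearly $q\ne0$. Let $0<c<1$. For $R=2^{-j}cQ\ge1$ with $j\ge0$, let $X_R$ be the set of remaining $x$ for which \eqref{mink} has a primitive solution with $R/2<q\le R$.

Fix one such $\vv$. The inequality for $U$ confines $x$ to an interval of length $4/(\lambda R)$. On each side of $p_1/q$ the function $W$ is monotonic, so the inequality for $W$ defines an arc on which $\int|x-p_1/q|\,d\xi\le4\delta/R$. The half of this arc (by length) farther from $p_1/q$ has $\ell_A\theta_A\le4\delta/R$. By \eqref{cut}, the set of $x$ for which $\vv$ solves \eqref{mink} thus has measure at most an absolute multiple of
$$
r_R:=\min\big\{(\lambda R)^{-1},\ \Lambda\sqrt{Q/R}\,\big\}.
$$

Put $h_R=\max\{\delta/R,R^{-2}\}$. If $h_R>|J|$, then $R\ll1$, only $O(1)$ vectors occur, and $|X_R|\ll r_R$. Otherwise consider the $h_R$-caps $B$. If $x\in X_R$ lies under $B$, then $h_R\le\lambda^2\ell_B^2$. Thus $\ell_B\ge(\lambda R)^{-1}$, and \eqref{mink} gives $|\vv|^*_B\le3R$. By Lemma~\ref{count}, the part of $X_R$ under $B$ has measure at most an absolute multiple of
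$$
r_RR^3h_R\ell_B+r_R+\ell_B\min\{1,r_RR^2/\omega(B)\}.
$$
For these caps, Theorem~\ref{t6} and \eqref{omin} give $V(t)\ll\min\{1,t\Lambda(h_R)\}\le(t\Lambda(h_R))^{1/2}$ for all $t>0$. Sum over $B$, using \eqref{layer} and \eqref{scale}. In either case we obtain
$$
|X_R|\le C_0\,r_RR^3h_R|J|+O\Big(r_Rh_R^{-1/2}+\big(r_RR^2\Lambda\sqrt{h_R/h}\,\big)^{1/2}\Big),
$$
with $C_0\ge1$ absolute. For $R\ge1/\delta$ this is at most
$$
C_0|J|R/Q+O\big(\lambda^{-1}(\delta R)^{-1/2}+\ve^{1/2}(R/Q)^{1/4}\big).
$$
For $R<1/\delta$ we use $\Lambda\le\delta=\sqrt{\lambda h}$ and get
$$
|X_R|\ll\big(Rr_R\sqrt\lambda\,\big)^{1/2}\le\min\{\lambda^{-1/4},\lambda^{1/2}(\delta R)^{1/4}\}.
$$
Altogether $\sum_R|X_R|\le2C_0c|J|+O(\ve^{1/2}+\lambda^{-1/4}\log\lambda)$.

Take $c=1/(8C_0)$. If $\ve$ is small enough, then for undiscarded $x$ forming at least half of $J$ we have $q>cQ$, $|x-p_1/q|\le(c\delta Q^2)^{-1}$ and $p_1/q\in J$. Applying \eqref{tan} to an arc from $x$ to $p_1/q$ gives
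$$
|f(p_1/q)-p_2/q|\le|W|/q+\lambda^2|x-p_1/q|^2\le\frac{\delta}{cQ}+\frac1{(cQ)^2}\le\frac{2\delta}{cQ}.
$$
Finally, apply this conclusion with $c\delta/2$ in place of $\delta$, which does not increase $\Lambda$. The theorem follows with $C_1=2/c^2$.\qed

\subsection{Proof of Theorem~\ref{t4}}

Here the result of Kleinbock and Margulis is available. A function $\chi\ge0$ is \emph{$(C,\frac12)$-good} on an interval if $|\{x\in X:\chi(x)<\ve\sup_X\chi\}|\le C\ve^{1/2}|X|$ for all subintervals $X$ and all $\ve>0$. For a lattice $\Gamma\subset\R^3$ of positive rank, $\|\Gamma\|$ denotes the supremum norm of the exterior product of a basis.

\begin{theoremKM}[{\cite[Theorem~5.2]{KM}}]
Let $g:\R\to\operatorname{GL}_3(\R)$ be continuous and $0<\rho\le\frac13$. Suppose that for every non-zero primitive sublattice $\Gamma\subset\Z^3$ the function $\|g(x)\Gamma\|$ is $(C,\frac12)$-good on $\R$ and has supremum at least $\rho$ on $J$. Then for every $\ve>0$
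$$
\big|\{x\in J:|g(x)\va|_\infty<\ve\text{ for some }\va\in\Z^3\setminus\{0\}\}\big|\ll_C(\ve/\rho)^{1/2}|J|.
$$
\end{theoremKM}

Implied constants now depend on $c_1$ and $c_2$. We may assume that $I=\bar J$ and that $\delta Q$ and $Q|J|^2$ are large, so that $|J|\ge\sqrt h$. By \cite[Theorem~7]{BZ}, $f$ is $C^1$ and the difference quotients of $f'$ lie in $[c_1,c_2]$. Extend $f$ to $\R$ with this property. The norms of \S\ref{s2} and Lemma~\ref{growth} make sense for all arcs of the graph of $f'$, and now $\theta_A\asymp\ell_A$.

Define $g(x)\va=(F/\sqrt h,\,G,\,\sqrt h\,a_2)$, so that $\det g(x)=1$. This settles the case $\Gamma=\Z^3$. If $\Gamma=\Z\va$, put $|\Gamma|_A=|\va|_A$. If $\Gamma=\Z\va+\Z\va'$, put $|\Gamma|_A=|\va\times\va'|^*_A$. In both cases
\begin{equation}\label{gx}
\|g(x)\Gamma\|\asymp\sqrt h\,|\Gamma|_B\qquad\text{if $x$ lies under an arc $B$ with }\ell_B\asymp\sqrt h.
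\end{equation}
In particular, $\|g(x)\Gamma\|$ varies by a bounded factor on intervals shorter than $\sqrt h$.

Let $\ell_A\ge\sqrt h$, and divide $A$ into $k$ arcs of equal length between $\sqrt h$ and $2\sqrt h$. They form $O(1)$ uniform families. Put $Y=k^2\sqrt h\,|\Gamma|_A$. Directly from the definitions, $\|g(x)\Gamma\|\ll Y$ under $A$. By \eqref{gx} and Lemma~\ref{growth}, the inequality $\|g(x)\Gamma\|<\ve Y$ has solutions under only $O(\ve^{1/2}k)$ of the $k$ arcs. Hence $\|g(x)\Gamma\|$ is $(O(1),\frac12)$-good, and its supremum under $A$ is $\asymp Y$. For the arc over $J$ we have $Y\gg|J|^2/\sqrt h$ by \eqref{omin}. So Theorem~KM applies with $\rho\asymp\min\{1,|J|^2/\sqrt h\}$.

All caps have length $O(\sqrt h)$. All but the last two lie on the graph of $f'$ and have $\ell_B\asymp\sqrt h$. By \eqref{gx} and Theorem~KM,
$$
V(t)\ll\sqrt h+|J|\big(t\sqrt h+th/|J|^2\big)^{1/2}.
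$$
Also $n\ll|J|/\sqrt h=(\delta Q)^{-3/2}\,\delta Q^2|J|$. The theorem now follows from Lemma~\ref{red}.\qed

\section{Proofs of Theorems~\ref{t3} and \ref{t5}}

\subsection{Proof of Theorem~\ref{t3}}

By a \emph{polygon of height $H$} we mean a finite maximum of functions $-(a_0+a_1x)/a_2$ with $\va\in\Z^3$ and $|\va|_\infty\le H$.

\begin{lemma}\label{poly}
Let $\phi:[0,1]\to\R$ have bounded slope, and let its graph lie on the lower half of a circle with rational centre and radius $r\sqrt3$, $r\in\N$. For every $H\ge1$ there is a polygon $g$ of height $O_\phi(H)$ with $|g-\phi|\ll_\phi H^{-2}$ on $[0,1]$.
\end{lemma}

\begin{proof}
After a rational translation and dilation, the circle is $x^2+y^2=3$. Fix a point $(x,y)$ of the graph, and form $F$ and $G$ there using $\phi$. Then
$$
3(a_1^2+a_2^2)-a_0^2=F^2-2a_0F+y^2G^2.
$$
The left-hand side does not vanish on $\Z^3\setminus\{0\}$. The right-hand side is bounded in absolute value by a constant times the square of the norm $\max\{H|F|,|G|,|a_2|/H\}$. So the first minimum of this norm is $\gg1$. Its unit ball has volume $8$, and by Minkowski's second theorem the covering radius of $\Z^3$ is $O(1)$.

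Hence there is an integer vector with $F\ll H^{-1}$, $G\ll1$ and $a_2\asymp H$. At $x$, the corresponding affine function differs from $\phi$ by $O(H^{-2})$ in value and by $O(H^{-1})$ in slope. Since $\phi''\gg1$, it is at most $\phi+O(H^{-2})$ on the whole interval. Let $g$ be the maximum of these functions as $x$ varies.
\end{proof}

\noindent\textbf{Part (A).} Take $\phi(x)=-\sqrt{3-x^2}$, $H=c/\delta$ with $c$ small, and $f=g+2h$. Since $h\le\delta^2$, we have $|f-\phi|\ll\delta^2$, and so $\Lambda\ll\delta$. A point counted by $N_f$ would satisfy $h\le p_2/q-g(p_1/q)\le3h$. For the side $\va$ of $g$ over $p_1/q$, we would get $0<|\va\cdot\vv|\ll HQh=c$. This is impossible for small $c$, since $\va\cdot\vv\in\Z$.

\medskip

\noindent\textbf{Part (B).} Write $D_tf(x)=f(x-t)-2f(x)+f(x+t)$ for $t>0$ and $x\pm t\in[0,1]$. Let $\cG$ be the set of Lipschitz functions on $[0,1]$ such that $D_tf\ge t^\kappa+\ve t^2$ for some $\ve=\ve(f)>0$. It contains $x^2$. By considering $t\le t_0$ and $t\ge t_0$ separately, we see that for $f\in\cG$ and Lipschitz $\tilde f$
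\begin{equation}\label{stab}
D_t\tilde f\ge2t_0^{\kappa-2}t^2\text{ for all }t\quad\text{and}\quad|\tilde f-f|\le\ve(f)t_0^2/8\qquad\Longrightarrow\qquad\tilde f\in\cG.
\end{equation}

Let $f\in\cG$. For a large fixed $r$, the graph of $f$ is supported from below at each point by an arc of a circle of radius $r\sqrt3$. Take the maximum of finitely many such arcs, after moving their centres slightly to rational points. We obtain a function $\phi$ arbitrarily close to $f$, with $D_t\phi\ge t^2/(2r)$. By \eqref{stab}, $\phi\in\cG$.

By Lemma~\ref{poly}, there is $C\ge1$ such that for each $H$ some polygon $g$ of height $CH$ satisfies $|g-\phi|\le CH^{-2}$. Put
$$
\tilde f=(1-\eta)g+\eta\phi+2C\eta H^{-2},\qquad\text{where }\eta=H^{2-\kappa}\log H.
$$
For large $H$ we have $|\tilde f-\phi|\le3CH^{-2}$ and $D_t\tilde f\ge\eta t^2/(2r)$. The number $t_0=(\eta/4r)^{1/(\kappa-2)}$ satisfies $t_0H\to\infty$, so $\tilde f\in\cG$ by \eqref{stab}. Moreover, $C\eta H^{-2}\le\tilde f-g\le3C\eta H^{-2}$.

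It follows that for each $H_0$ the functions $f$ such that
\begin{equation}\label{baire}
H^{-\kappa}<f-g<H^{-\kappa}\log^2H\quad\text{for some $H>H_0$ and some polygon $g$ of height $H\log H$}
\end{equation}
form a dense open subset of the uniform closure of $\cG$. By Baire's theorem, some $f$ in this closure satisfies \eqref{baire} for arbitrarily large $H$. Since $D_tf\ge t^\kappa$, it has type $\kappa$ on $I=[\frac14,\frac34]$.

Given $\tau>1/(\kappa-1)$, put $Q=H^{\kappa/(1+\tau)}$ and $\delta=Q^{-\tau}$, so that $h=H^{-\kappa}$. As in part (A), a counted point would give $0<|\va\cdot\vv|\le2QH^{1-\kappa}\log^3H$. The right-hand side tends to zero, because $\kappa/(1+\tau)<\kappa-1$.\qed

\begin{remark}\label{rlog}
To see that \eqref{asy} is sharp, fix $0<\gamma<1$. Let $\ell=Q^{-\gamma}$, $\delta=Q^{-1}$ and $T=Q^{\min\{\gamma,1-\gamma\}/3}$. On $[0,1]$, let $f$ be the maximum of $x^2-\ell^2$ and the tangents to $y=x^2$ at the reduced fractions $k/w\in[0,1)$ with $w\le T$. For large $Q$, the function $f$ agrees with the tangent on $[k/w,k/w+\ell]$, and $\Lambda\asymp\ell$. This interval contains $\gg\ell Q^2/w^2$ reduced fractions $k'/w'$ with $w'\le Q/(2w)$. Each gives a point $\big(\frac12(\frac kw+\frac{k'}{w'}),\frac{kk'}{ww'}\big)$ on the graph with denominator at most $Q$. Summing over $k/w$ gives $N_f\gg_\gamma Q^2\Lambda\log Q$, while the main term is $O(Q)$.
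\end{remark}

\subsection{Proof of Theorem~\ref{t5}}

We follow the standard route of \cite{BDV,VV}.

\medskip

\noindent\textbf{Part (A).} Since $s>2-3/\kappa$, we can fix $\tau$ with $\frac{2-s}{1+s}<\tau<\frac1{\kappa-1}$. The series converges for $\psi(q)=q^{-\tau}$. Also, $\Lambda\log Q=o(\delta)$ whenever $\delta\gg Q^{-\tau}$.

Suppose that the series converges. We may replace $\psi(q)$ by $\max\{\psi(q),q^{-\tau}\}$. Since $f$ is Lipschitz, \eqref{asy} shows that the points $x$ having an approximation with $2^t<q\le2^{t+1}$ and $p_1/q\in I$ are covered by $O_f(4^t\psi(2^t))$ intervals of length $2^{1-t}\psi(2^t)$. As $\sum_t2^{(2-s)t}\psi(2^t)^{1+s}<\infty$, we get $\cH^s(\cS_f(\psi))=0$.

For divergence we use the ubiquity theorems of \cite[\S3]{BDV}, in the following form. Let points $x_i\in I$ have weights $q_i$, with finitely many weights below any bound. Suppose that $\rho_t\to0$ and that, for every interval $J\subset I$ and all large $t$, the $\rho_t$-neighbourhoods of the points of weight at most $2^t$ cover half of $J$. Let $\Psi$ be decreasing, with $\Psi(2^{t+1})\le\frac12\Psi(2^t)$ and $\sum_t\Psi(2^t)^s/\rho_t=\infty$. Then the set of $x\in I$ with $|x-x_i|<\Psi(q_i)$ for infinitely many $i$ has $\cH^s$-measure $\cH^s(I)$.

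Replacing $\psi(q)$ by $\min\{\psi(q),q^{-1/2}\}$ preserves divergence, by Cauchy condensation. By the convergence case we may then also assume that $\psi(q)\ge q^{-\tau}$. Take the points $p_1/q\in I$ with $\|qf(p_1/q)\|\le\psi(q)/2$, weighted by $q$. Theorem~\ref{t2} with $Q=2^t$ and $\delta=\psi(Q)/2$ gives the covering hypothesis with $\rho_t=2C_1/(4^t\psi(2^t))$. Put $\Psi(q)=c\psi(q)/q$, where $c$ is small in terms of the Lipschitz constant of $f$. Then $\sum_t\Psi(2^t)^s/\rho_t=\infty$, and the resulting set is contained in $\cS_f(\psi)$.

\medskip

\noindent\textbf{Part (B).} Let $\kappa\le3$ and $\psi(q)=q^{-\tau}$ with $\frac12<\tau<1$. By \eqref{asy}, the intervals used in the convergence argument have total length $O_f(Q^{1-2\tau}+Q^{2-4(1+\tau)/3}\log Q)$, where $Q=2^t$. This is summable over $t$, so the graph is extremal.

Let $\kappa>3$, and take $f$ as in \eqref{baire}. For every $x\in I$ and arbitrarily large $H$ there is $\va\in\Z^3$ with
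$$
|\va|_\infty\le H\log H\qquad\text{and}\qquad0<|a_0+a_1x+a_2f(x)|<H^{1-\kappa}\log^3H.
$$
By Khintchine's transference principle, $\cS_f(q^{-\tau})=I$ for all $\tau<(\kappa-1)/(\kappa+1)$. This bound exceeds $\frac12$, so the graph is not extremal.\qed

\end{document}
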